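\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{para}[subsection]{}

\newcommand{\F}{{\mathbb F}}
\newcommand{\Ga}{{\mathbb G}_a}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\centerline{\LARGE Unlikely intersections in additive groups}
\vspace{3pt}
\centerline{\LARGE with Frobenius structure}
\vspace{20pt}
\centerline{\large Claude. Autonomous unpublished manuscript}

\bigskip
\section{Introduction}

Let $\F_q$ be a finite field of characteristic $p$ with algebraic closure $k$,
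and let $X\subset\Ga^n$ be an irreducible curve over an algebraically closed
field $K\supset k$. We determine when $X$ has infinitely many points satisfying
two independent relations
$$\rho_1(x_1)+\dots+\rho_n(x_n)=0,$$
where the $\rho_j$ are additive polynomials over $\F_q$ which may vary with the
point. This happens exactly when two independent forms of this kind map $X$ onto
a curve defined over $k$ (Thm.~\ref{thmA}). For $q=p$ this settles, for all $n$,
the finiteness conjecture of Brownawell and Masser \cite{BM}, who proved the
case $n=3$. We also prove non-density theorems for subvarieties of any dimension
in any commutative algebraic group over $\F_q$, for instance in a product of
Witt vector groups (Thm.~\ref{thmB} and \ref{thmC}).

For tori in characteristic $0$, the corresponding results are due to Bombieri,
Masser and Zannier \cite{BMZ1}, \cite{BMZ2}, Maurin \cite{Mau} and Habegger
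\cite{Ha}. The study of such questions for curves in characteristic $p$ was
begun by Masser \cite{Mas}. Ghioca, Hsia and Tucker \cite{GHT} obtained a
finiteness theorem for pairs of relations of a special shape on rational
curves. Masser's conjecture for curves in tori is proved in the recent
preprint \cite{GF}.

Our proofs rest on a form of Ax's theorem \cite{Ax} on formal subgroups. The
idea of deducing finiteness statements from Ax's results by compactness is due
to Zilber \cite{Zi}. Theorems of Ax's type in characteristic $p$ are found in
Kowalski \cite{Ko} and in \cite{GF}. We prove the version that we use, and we
claim no priority for the part of it contained in \S4. Additive groups raise
two further difficulties. Their subgroups move in algebraic families, so we must
show that the subgroup in Ax's theorem can be chosen over $k$. Moreover, the
exact criterion requires control of points which are more and more inseparable
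over a field of definition of $X$.

The results are stated in \S3. Ax's theorem is proved in \S4 and \S5. In \S6 we
apply it to limits of subgroups and obtain Thm.~\ref{thmB} and \ref{thmC}. The
proof of Thm.~\ref{thmA} occupies \S7 and \S8.

\section{Additive forms and formal groups}

Varieties are reduced and irreducible. A \emph{group} is a smooth connected
commutative algebraic group, and a \emph{subgroup} is closed, smooth and
connected. For a subgroup $B$ of $G$, we write $\pi_B:G\to G/B$ for the
quotient map.

\begin{para}\label{forms}
Let $F$ be the map $x\mapsto x^p$. The ring $k[F]$ of additive polynomials is
left and right Euclidean. Let $D$ be its skew field of fractions, and let
$D_q\subset D$ be that of $\F_q[F]$. Then $D$ is the union of the $D_{q'}$ for
the powers $q'$ of $q$. If $p^h$ is a power of $q$, then $\F_p(F^h)$ is a
central subfield of $D_q$, over which $D_q$ has finite dimension. If
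$k\subset k'\subset L$ are algebraically closed fields, then $L/k'$ is a left
vector space over $D$.

A \emph{$k$-form} (resp.\ \emph{$\F_q$-form}) on $\Ga^n$ is a homomorphism to
$\Ga$ over $k$ (resp.\ $\F_q$). We view it as a row vector with entries in
$k[F]$. Independence of forms means left linear independence over $D$. Recall
that $r$ forms are independent if and only if they define a surjection onto
$\Ga^r$, and that a closed subgroup scheme of codimension $r$ over $k$ (resp.\
$\F_q$) is killed by $r$ independent $k$-forms (resp.\ $\F_q$-forms).
\end{para}

\begin{para}\label{hull}
Let $G$ be a group over $k$, let $Z$ be a variety over an algebraically closed
field $C\supset k$, and let $f:Z\to G_C$ be a morphism. There is a smallest
subgroup $B$ of $G$ \emph{defined over $k$} such that $f(Z)$ lies in a coset of
$B_C$. We call it the \emph{hull} of $f(Z)$. The hull does not change when $C$
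is enlarged. If $G=\Ga^n$, the hull is $G$ if and only if no non-zero $k$-form
is constant on $f(Z)$.
\end{para}

\begin{para}\label{image}
We write $\wh G$ for the formal completion of $G$ at $0$. Formal subgroups need
not be reduced, and their dimension is the Krull dimension.

Let $E$ be a field, and let $E[[Y]]\to E[[U]]$ be a local $E$-homomorphism of
power series rings in finitely many variables, with kernel $J$. We call
$\Spf E[[Y]]/J$ the \emph{image} of the corresponding morphism. If $a:E\to R$ is
a homomorphism to an Artin local ring, the kernel of $R[[Y]]\to R[[U]]$ is the
ideal $a^*J$ generated by $J$. Indeed, a continuous linear map of linearly
compact vector spaces has closed image, and closed subspaces have topological
complements. In this sense images commute with base change. For the same reason
they commute with products. In particular, the image of a homomorphism of smooth
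formal groups is a formal subgroup.
\end{para}

\begin{lem}\label{descent}
Let $E/C$ be a field extension and let $J$ be an ideal of $E[[Y]]$. Suppose given
a family of pairs of $C$-homomorphisms $a,b:E\to R$ to Artin local rings, such
that $a^*J=b^*J$ for each pair. Suppose that only the elements $g\in C$ satisfy
$a(g)=b(g)$ for all pairs. Then $J$ is generated by an ideal of $C[[Y]]$.
\end{lem}

\begin{proof}
Take the reduced echelon basis of $(J+(Y)^j)/(Y)^j$ with respect to the
monomials. Its images under $a$ and $b$ are bases of the same $R$-module, in
reduced echelon form with the same pivots. Hence they coincide, and the basis
has coefficients in $C$. Now pass to the limit over $j$.
\end{proof}

\section{Unlikely intersections}

Let $K\supset k$ be algebraically closed. For a group $G$ over $\F_q$, let
$G^{[r]}$ be the union of the sets $H(K)$, where $H$ ranges over the closed
subgroup schemes of $G$ over $\F_q$ of codimension $\geq r$, connected or not.
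For $G=\Ga^n$, this is the set of points killed by $r$ independent
$\F_q$-forms.

\begin{thm}\label{thmA}
Let $G=\Ga^n$ with $n\geq2$, and let $X\subset G_K$ be an irreducible closed
curve. The following conditions are equivalent.

\medskip
{\rm(a)} $X(K)\cap G^{[2]}$ is infinite.

\medskip
{\rm(b)} There is a surjective homomorphism $\pi:G\to\Ga^2$ over $\F_q$ such
that the closure of $\pi(X)$ is a curve defined over $k$.
\end{thm}

\begin{para}\label{easy}
Condition (b) says that there are two independent $\F_q$-forms whose
restrictions to $X$ are algebraically dependent over $\F_p$ and are not both
constant. In particular, $X(K)\cap G^{[2]}$ is finite if any two independent
forms are algebraically independent over $\F_p$ on $X$.

The implication (b)$\Rightarrow$(a) is elementary. The set $\pi(X(K))$ contains
infinitely many points of $k^2$, and each of them is killed by some $F^j-1$.
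Note also that (b) holds if a non-zero $\F_q$-form vanishes on $X$: pair this
form with a coordinate which is not constant on $X$.
\end{para}

For a subset $Y$ of the $K$-points of a variety over $k$, let $\dim_kY$ be the
dimension of the smallest closed subset defined over $k$ which contains $Y$.

\begin{thm}\label{thmB}
Let $G$ be a group over $\F_q$, and let $X\subset G_K$ be a closed subvariety of
dimension $d$.

\medskip
{\rm(1)} Assume $\dim_k\pi_B(X)\geq\min(d+1,\dim G/B)$ for every subgroup $B$
over $k$. Then $X(K)\cap G^{[d+1]}$ is not Zariski dense in $X$.

\medskip
{\rm(2)} Let $d=1$, and assume only that $\dim_k\pi_B(X)\geq2$ for every
subgroup $B$ over $\F_q$ of codimension $\geq2$. Then $X(K)\cap G^{[2]}$ is
finite.
\end{thm}

Let $V\subset G_K$ be a closed subvariety. We call a subvariety $Y\subset V$
\emph{anomalous} if it lies in a coset of a subgroup $H$ over $\F_q$ and
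$\dim Y>\max(0,\dim V+\dim H-\dim G)$.

\begin{thm}\label{thmC}
Assume $\dim\pi_B(V)=\min(\dim V,\dim G/B)$ for every subgroup $B$ over $k$.
Then the union of the anomalous subvarieties of $V$ is not Zariski dense
in $V$.
\end{thm}

\begin{para}
The field $\F_q$ cannot be replaced by $k$ in the definition of $G^{[r]}$. Take
$t\in K\smallsetminus k$ and $X=\{(u,u+t,u(u+t))\}\subset\Ga^3$. For $c\in k$,
the point with $u=c$ satisfies $x_3-cx_2=0$ and $(F^j-1)x_1=0$ for some $j$.
Nevertheless (b) fails for every $q$. To see this, note that the closure of $X$
over $k$ is the surface $x_3=x_1x_2$. Suppose two independent $k$-forms are
algebraically dependent on it. By elimination we may take them to be
$\lambda(x_1,x_2)$ and $\lambda'(x_1,x_2)+\rho(x_3)$, and necessarily
$\rho\neq0$. Let $s\mapsto(a(s),b(s))$ be a non-zero homomorphism
$\Ga\to\Ker\lambda$. The second form must be constant on the general translate
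of its image. This forces $\rho(x_1b(s)+x_2a(s))=0$ identically, which is
absurd.
\end{para}

\section{Images of formal neighborhoods}

\begin{para}\label{setup}
Let $G$ be a group over $k$, and let $y:\wh G\to Q$ be a homomorphism over $k$
to a smooth commutative formal group $Q=\Spf k[[Y_1,\dots,Y_r]]$. Put
$H=\Ker y$.

Let $C\supset k$ be algebraically closed, let $Z$ be a variety over $C$, and let
$f:Z\to G_C$ be a morphism. Let $z=z(s)\in Z(C[[s_1,\dots,s_w]])$ satisfy the
following conditions.

\medskip
(i) The morphism $z:\Spec C[[s]]\to Z$ is dominant.

(ii) The map $\wh\sO_{Z,z(0)}\to C[[s]]$ is surjective.

(iii) $y\big(f(z(s))-f(z(0))\big)=0$.
\end{para}

\begin{thm}\label{ax}
Let $B$ be the hull of $f(Z)$. Then
$$\dim B-\dim(\wh B\cap H)\leq\dim Z-w.$$
\end{thm}

The proof ends in \ref{endax}. In this section we treat the smallest subgroup
$B_0\subset G_C$, defined over $C$, which has a coset containing $f(Z)$.

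\begin{para}
Let $R$ be an Artin local $C$-algebra. For points $a,b\in Z(R)$ which agree
modulo the maximal ideal, put
$$[a,b]=y(f(b)-f(a))\in Q(R).$$
Then $[a,b]+[b,c]=[a,c]$. Let $E=C(Z)$. We call $a\in Z(R)$ \emph{generic} if it
comes from a $C$-homomorphism $E\to R$, which we also denote by $a$.

Let $\eta\in Z(E)$ be the generic point, and let $(P,\fm)$ be the complete local
ring of $Z_E$ at $\eta$. It is a power series ring over $E$ in $\dim Z$
variables. The rule $b\mapsto[\eta,b]$ defines a morphism
$\theta:\Spf P\to Q_E$. Let $\Spf A$ be its image, so that
$A=E[[Y]]/J\subset P$.
\end{para}

\begin{lem}\label{flat}
The ring $P$ is flat over $A$, and $\dim A\leq\dim Z-w$.
\end{lem}

\begin{proof}
Let $\fm^{[p^m]}$ be the ideal generated by the $p^m$-th powers of the elements
of $\fm$. Put
$$P_m=P/\fm^{[p^m]}=E\otimes_{E^{p^m}}E,$$
and let $A_m=A/\fa_m$ be the image of $A$ in $P_m$. We first show that $P_m$ is
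free over $A_m$.

Let $G[F^m]$ be the $m$-th Frobenius kernel, let $H_m=H\cap G[F^m]$, and let
$f_m:Z\to(G/H_m)_C$ be induced by $f$. The morphism $b\mapsto f(b)-f(\eta)$
sends $\Spec P_m$ into $G[F^m]_E$. The finite group scheme $G[F^m]/H_m$ is a
closed subscheme both of $Q$ and of $G/H_m$. Hence $A_m$ is the ring of
functions on the scheme-theoretic image of $\Spec P_m$ in $(G/H_m)_E$ under
$b\mapsto f_m(b)-f_m(\eta)$. Translation by $f_m(\eta)$ does not change this
subring of $P_m$. So if $U\subset G/H_m$ is an affine open set containing
$f_m(\eta)$, then
$$A_m=E\otimes_{E^{p^m}}E_m,\qquad E_m=E^{p^m}[f_m^*\sO(U)]\subset E.$$
As $E_m$ is a field, $P_m=A_m\otimes_{E_m}E$ is free over $A_m$.

Let $\xi$ be in the kernel of $\fm_A\otimes_AP\to P$. Its image in
$\fm_{A_m}\otimes_{A_m}P_m$ is zero for every $m$. Thus $\xi$ lies in the sum of
the images of $\fa_m\otimes P$ and $\fm_A\otimes\fm^{[p^m]}$. Since $A$ is
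complete and $\bigcap\fa_m=0$, Chevalley's lemma shows that every power of
$\fm_A$ contains some $\fa_m$. Hence
$\xi\in\bigcap_j\fm^j(\fm_A\otimes_AP)=0$. By the local criterion of flatness,
$P$ is flat over $A$, and so
$$\dim A=\dim Z-\dim P/\fm_AP$$
(see \cite[Thm.~22.3 and 15.1]{Mat}).

Let $\Omega$ be the field of fractions of $C[[s]]$. By (i), $z$ embeds $E$ in
$\Omega$. Let $\varepsilon=(\varepsilon_1,\dots,\varepsilon_w)$ be new
variables. By (iii) we have
\begin{equation}\label{leaf}
y\big(f(z(s+\varepsilon))-f(z(s))\big)=0
\end{equation}
over $C[[s,\varepsilon]]$. The argument of $y$ vanishes modulo $(\varepsilon)$,
so this also holds over $\Omega[[\varepsilon]]$. The point $z(s+\varepsilon)$
defines a homomorphism $\Omega\,\wh\otimes_EP\to\Omega[[\varepsilon]]$. It is
surjective, because by (ii) the Jacobian matrix of $z$ has rank $w$. It kills
$\fm_A$ by \eqref{leaf}. Hence $\dim P/\fm_AP\geq w$.
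\end{proof}

\begin{prop}\label{overC}
There is a formal subgroup $S\subset Q_C$ of dimension at most $\dim Z-w$ such
that $y(\wh B_0)\subset S$.
\end{prop}

\begin{proof}
For a generic point $a\in Z(R)$, the ideal $a^*J$ defines the image of the
morphism $[a,\cdot\,]$ from the completion of $Z_R$ along $a$ to $Q_R$
(\ref{image}). Take $R=\Omega[\varepsilon]/(\varepsilon)^m$, $a=z(s)$ and
$b=z(s+\varepsilon)$. Both points are generic, and the completions of $Z_R$
along them are the same. By \eqref{leaf} we have $[a,\cdot\,]=[b,\cdot\,]$, and
therefore $a^*J=b^*J$. An element $g\in\Omega$ with $g(s+\varepsilon)=g(s)$ lies
in $\bigcap_m\Omega^{p^m}=C$. So Lem.~\ref{descent} gives $\Spf A=S_E$ for a
closed formal subscheme $S\subset Q_C$. Its dimension is bounded by
Lem.~\ref{flat}. Since $S$ is defined over $C$, we have
\begin{equation}\label{inS}
[a,b]\in S(R)\quad\text{for all $R$, all generic $a$, and all $b$ congruent to $a$.}
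\end{equation}

Let $b_1,b_2$ be the two tautological points of $Z$ over an Artin quotient of
$P\,\wh\otimes_EP$. They are congruent to $\eta$, hence generic. By \eqref{inS},
the point $\theta(b_2)-\theta(b_1)=[b_1,b_2]$ lies in $S$. The image of
$\theta\times\theta$ is $S_E\times S_E$. Thus $S$ is stable under subtraction,
and is a formal subgroup.

For large $\nu$, the morphism
$$\mu:Z^{2\nu}\to B_0\;;\quad(x_j)_j\mapsto\sum_j(-1)^jf(x_j)$$
is dominant. Let $L$ be the function field of $Z^{2\nu}$ and let
$\xi\in Z^{2\nu}(L)$ be the generic point. All components of $\xi$ are generic.
By \eqref{inS}, the morphism $x\mapsto y(\mu(x)-\mu(\xi))$ sends the completion
of $Z_L^{2\nu}$ at $\xi$ into $S_L$. As $\mu_L$ is flat at $\xi$, it is
injective on complete local rings. Hence $y(\wh B_0)\subset S$.
\end{proof}

\section{Fields of definition}

We keep the notation of \S4. The subgroup $B_0$ need not be defined over $k$,
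but its image in $Q$ is.

\begin{prop}\label{rigid}
The image $I\subset Q_C$ of $\wh B_0$ under $y$ is defined over $k$.
\end{prop}

\begin{proof}
Let $N=\wh B_0\cap H_C$. Its scheme-theoretic closure in $B_0$ is a subgroup
scheme. By \ref{setup} (i) and (iii), this closure contains $f(Z)-f(z(0))$, so it
is $B_0$. In other words,
\begin{equation}\label{dense}
\sO_{B_0,0}\to\sO(N)\quad\text{is injective.}
\end{equation}

Choose a field $C_0\subset C$, finitely generated over $k$, over which $B_0$ is
defined. We regard $B_0$, $N$ and $I$ as objects over $C_0$; then \eqref{dense}
still holds. Let $\pi:G_{C_0}\to G'=G_{C_0}/B_0$ be the quotient map, and let
$M=y^{-1}(I)$. This formal subgroup contains $H$ and $\wh B_0$. Since $\pi$ is
smooth, it has a formal section. Hence $M=\pi^{-1}(M')$ for a closed formal
subscheme $M'$ of $\wh{G'}$.

Let $R=(C_0\otimes_kC_0)/\Delta^m$, where $\Delta$ is the ideal of the diagonal.
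Let $a,b:C_0\to R$ be the two natural maps. Both are finite, and they agree
modulo the maximal ideal of $R$. We indicate base change along them by
subscripts. Consider
$$\psi:(B_0)_b\subset G_R\xrightarrow{\ \pi_a\ }G'_a.$$
This morphism is zero modulo the maximal ideal of $R$. So it factors through a
finite infinitesimal neighborhood of the zero section. Consequently, for every
\emph{formal} function $g$ in the ideal of $M'_a$, the pull-back $\psi^*g$ is a
\emph{regular} function on $(B_0)_b$.

Since $H$ is defined over $k$, we have $N_b\subset H_R\subset M_a$. Thus
$\psi^*g$ vanishes on $N_b$. By \eqref{dense} and flat base change, its germ at
the origin is zero. This proves $(\wh B_0)_b\subset M_a$, and hence
$I_b\subset I_a$. By symmetry $I_a=I_b$.

An element of $C_0$ on which $a$ and $b$ agree for all $m$ lies in
$\bigcap_jC_0^{p^j}=k$. We conclude by Lem.~\ref{descent}.
\end{proof}

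\begin{para}\label{endax}
Proof of Thm.~\ref{ax}. The sum of the conjugates of $B_0$ under $\Aut(C/k)$ is
defined over $k$, and so it equals $B_C$. It is already the sum of finitely many
conjugates $B_1,\dots,B_j$. By Prop.~\ref{rigid}, $y$ maps each $\wh B_i$ into
the formal subgroup $I$. The sum map $\prod B_i\to B_C$ is flat, and therefore
$y(\wh B_C)\subset I\subset S$. The closed fiber of $\wh B_C\to S$ is
$(\wh B\cap H)_C$. Hence $\dim B\leq\dim S+\dim(\wh B\cap H)$, and
Prop.~\ref{overC} gives the theorem. \qed
\end{para}

\section{Limits of subgroups}

\begin{para}\label{limits}
Suppose an ultrafilter is given on a set of indices $i$. The words ``almost all
$i$'' refer to it. Let $C$ be the ultraproduct of algebraically closed fields
$C_i$. A family of series $g_i\in C_i[[s]]$ has a coefficientwise \emph{limit} in
$C[[s]]$. Limits respect sums, products, and substitution of series without
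constant term. If all $g_i$ have coefficients in a fixed finite field, so does
the limit.

Let $G$ be a group over $\F_q$, and let $H_i$ be subgroups over $\F_q$. Almost
all of them have the same codimension $r$. Fix formal coordinates on $\wh G$
over $\F_q$. We can divide them into two sets $(u,v)$ so that, for almost all
$i$, $\wh H_i$ is a graph $v=h_i(u)$. The limit of the $h_i$ defines a smooth
formal subgroup $H\subset\wh G$ of codimension $r$, \emph{defined over $\F_q$}.
Addition identifies $H\times\{u=0\}$ with $\wh G$. So $Q=\wh G/H$ is a smooth
formal group, and $H$ is the kernel of a homomorphism $y$ as in \ref{setup}.
\end{para}

\begin{para}\label{germ}
Let $V$ be a variety over an algebraically closed field $k'\supset k$, and let
$f:V\to G_{k'}$ be a morphism. Let $(Y_i)_i$ be a family of subvarieties of $V$
of dimension $w$ whose union is dense. Assume that $f(Y_i)$ lies in a coset of a
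subgroup $H_i$ over $\F_q$.

Choose an ultrafilter such that, for every proper closed subset $V'\subset V$,
we have $Y_i\not\subset V'$ for almost all $i$. This is possible because $V$ is
irreducible. We may assume $V$ affine. Choose regular functions
$g_1,\dots,g_w$ on $V$ which form a separating transcendence basis of
$k'(Y_i)/k'$ for almost all $i$. They can be found in any finite set of
generators of $\sO(V)$.

Let $C_i$ be an algebraic closure of $k'(Y_i)$. Taylor expansion, with
$g_j\mapsto g_j+s_j$, gives a point $z_i\in Y_i(C_i[[s]])$ such that $z_i(0)$ is
the generic point. Let $z\in V(C[[s]])$ be the limit, and let $Z\subset V_C$ be
the Zariski closure of $z$. Conditions (i) and (ii) of \ref{setup} hold. So does
(iii), with $H$ the limit of the $H_i$, because $f(z_i(s))-f(z_i(0))$ lies in
$\wh H_i$. Thus Thm.~\ref{ax} applies to $Z$.

By the choice of the ultrafilter, $z(0)$ is a generic point of $V$ over $k'$.
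Since $Z$ passes through it, any subgroup $B$ over $k$ which has a coset
containing $f(Z)$ satisfies
\begin{equation}\label{fiber}
\dim\pi_Bf(V)\leq\dim V-\dim Z.
\end{equation}
\end{para}

\begin{prop}\label{degenerate}
In the situation of \ref{germ}, let $c=\dim V-w$, and assume that every $H_i$
has codimension $>c$. Then there is a subgroup $B$ over $k$ such that
$$\dim\pi_Bf(V)\leq c,\qquad\dim\pi_Bf(V)<\dim G/B.$$
\end{prop}

\begin{proof}
Let $B$ be the hull of $f(Z)$. The first inequality follows from \eqref{fiber},
since $\dim Z\geq w$. By Thm.~\ref{ax}, $\dim B\leq\dim H+\dim Z-w$. Hence
$$\dim G/B>c-(\dim Z-w)=\dim V-\dim Z,$$
and \eqref{fiber} gives the second inequality.
\end{proof}

For divisors we can choose the subgroup over $\F_q$.

\begin{prop}\label{divisor}
In the situation of \ref{germ}, assume that the $Y_i$ are divisors. Let $G_1$ be
the hull of $f(V)$, and assume that $G_1\cap H_i$ has codimension $\geq2$ in
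$G_1$ for all $i$. Then there is a subgroup $B'$ of $G$ over $\F_q$, of
codimension $\geq2$, such that $\pi_{B'}f$ is constant on $Z$ and
$\dim\pi_{B'}f(V)\leq1$.
\end{prop}

\begin{proof}
After a translation, $f$ maps $V$ into $G_1$. The group $G_1$ is defined over a
finite extension of $\F_q$. The reduced identity components $H_i'$ of the groups
$G_1\cap H_i$ are all defined over this same field. So \ref{germ} also applies to
$G_1$ and the $H_i'$, with the same $z$ and $Z$. If $Z=V_C$, the hull of $f(Z)$
is $G_1$. Then Thm.~\ref{ax} says that the limit of the $H_i'$ has codimension
$\leq1$ in $\wh G_1$, contrary to the assumption. Hence $\dim Z=w$.

Now apply Thm.~\ref{ax} to $G$ and $H$. It shows that the hull $B$ of $f(Z)$
satisfies $\dim(\wh B\cap H)=\dim B$, that is, $\wh B\subset H$. Let $B'$ be the
sum of the conjugates of $B$ over $\F_q$. As $H$ is defined over $\F_q$ and the
sum map is flat, $\wh{B'}\subset H$. So $B'$ has codimension $\geq2$. The last
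assertion is \eqref{fiber}.
\end{proof}

\begin{para}
Proof of Thm.~\ref{thmC}. If the anomalous subvarieties are dense, so are those
of some fixed codimension $c<\dim V$. Each of them lies in a coset of a subgroup
over $\F_q$ of codimension $>c$. Prop.~\ref{degenerate}, with $k'=K$, contradicts
the assumption on $V$. \qed
\end{para}

\begin{para}\label{spread}
Proof of Thm.~\ref{thmB}. Let $K_0=k(T)\subset K$ be a field of definition of
$X$, where $T$ is a variety over $k$. Let $V\subset T\times G$ be the closed
subvariety with generic fiber $X$, and let $f:V\to G$ be the projection. Then
$\dim\pi_Bf(V)=\dim_k\pi_B(X)$ for all $B$. A point $x\in X(K)$, together with
the generic point of $T$, has a closure $Y_x\subset V$ of codimension $\leq d$.
A dense set of points $x$ gives a dense family of subvarieties $Y_x$. If
$x\in G^{[d+1]}$, then $f(Y_x)$ lies in a coset of a subgroup $H_x$ over $\F_q$
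of codimension $>d$.

For (1), pass to a dense subfamily of constant codimension and apply
Prop.~\ref{degenerate}. In (2), the assumption gives
$\dim\pi_{H_x}f(V)\geq2$. Thus $Y_x\neq V$, and $G_1\cap H_x$ has codimension
$\geq2$ in the hull $G_1$ of $f(V)$. If there were infinitely many $x$,
Prop.~\ref{divisor} would contradict the assumption. \qed
\end{para}

\section{Curves in additive groups}

We turn to the implication (a)$\Rightarrow$(b) of Thm.~\ref{thmA}. Unlike
Thm.~\ref{thmB} (2), it also covers curves on which many forms are constant.
In \S7 and \S8 we assume that (a) holds and (b) fails, and we derive a
contradiction.

\begin{para}
Choose distinct points $x_1,x_2,\ldots\in X(K)$ and surjective homomorphisms
$\pi_i:\Ga^n\to\Ga^2$ over $\F_q$ with $\pi_i(x_i)=0$. By \ref{easy}, no non-zero
$\F_q$-form vanishes on $X$. Hence the $x_i$ are algebraic over any field of
definition of $X$. We may therefore assume that $K$ has finite transcendence
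degree over $k$. This degree is positive, since (b) holds for curves over $k$.
\end{para}

\begin{lem}\label{constants}
There are algebraically closed fields $K'\supset K$ and $k'\subset K'$ such that
$K'/k'$ has transcendence degree $1$ and $K\cap k'=k$.
\end{lem}

\begin{proof}
Let $t_1,\dots,t_e$ be a transcendence basis of $K/k$. Take new variables
$t_1',\dots,t_e'$, and work in an algebraic closure of $K(t')$. For
$2\leq j\leq e$, put
$$a_j=\frac{t_j'-t_j}{t_1'-t_1},\qquad b_j=t_j-a_jt_1=t_j'-a_jt_1'.$$
Let $k'$ be the algebraic closure of $k(a,b)$, and let $K'$ be that of
$k'(t_1)$. Since $k(t,t')=k(a,b,t_1,t_1')$, the elements $t_1,t_1'$ are
algebraically independent over $k'$. An automorphism over $k'$ which exchanges
them sends $K$ to $\overline{k(t')}$. Hence
$K\cap k'\subset K\cap\overline{k(t')}=k$.
\end{proof}

\begin{para}\label{three}
Replace $K$ by $K'$. Then $K/k'$ has transcendence degree $1$, and we have the
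following properties.

\medskip
(i) If $\pi:\Ga^n\to\Ga^2$ is a surjective homomorphism over $\F_q$ and $\pi(X)$
lies in a curve defined over $k'$, then $\pi$ is constant on $X$.

(ii) No non-zero $\F_q$-form maps $X$ to a point of $k'$.

(iii) No non-zero $k$-form on $\Ga^2$ is constant on $\pi_i(X)$.

\medskip\noindent
Indeed, a curve or a point defined both over the original field $K$ and over
$k'$ is defined over $k$. This gives (i). It also gives (ii), since a form with
constant value in $k$ has a non-zero multiple vanishing on $X$. In (iii), the
constant would be $0$, because $\pi_i(x_i)=0$. Then $\pi_i(X)$ would lie in a
curve over $k$. By (i) we would have $\pi_i(X)=0$, contrary to (ii).
\end{para}

\begin{para}\label{taylor}
Choose $t\in K\smallsetminus k'$, and let $K_s$ be the separable closure of
$k'(t)$ in $K$. For a tuple $x$ of elements of $K$, let $e(x)$ be the least
$e\geq0$ such that $F^ex$ has entries in $K_s$. Then $[K_s(x):K_s]=p^{e(x)}$.
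Replacing $t$ by a $p$-power root of $t$, we can put any given finite subset of
$K$ into $K_s$. This changes the function $e$ by a bounded amount. In particular
we assume that $X$ is defined over $K_s$.

Let $\tau:K_s\to K[[s]]$ be the Taylor expansion over $k'$, with $\tau(t)=t+s$.
For $g\in K_s$, we have $\tau(g)\equiv g\bmod s^{p^j}$ if and only if
$g\in K_s^{p^j}$.
\end{para}

\begin{prop}\label{unbounded}
We have $e(x_i)\to\infty$.
\end{prop}

\begin{proof}
Otherwise, after passing to a subsequence and changing $t$, all $x_i$ lie in
$K_s^n$. Let $k'(T)\subset K_s$ be a finite extension of $k'(t)$ over which $X$
is defined. As in \ref{spread}, we obtain a surface $V\subset T\times\Ga^n$ over
$k'$, a projection $f:V\to\Ga^n$, and infinitely many curves $Y_i\subset V$. The
function $t$ is separating on every $Y_i$, so we can take $g_1=t$ in
\ref{germ}. Then $Z$ dominates $T_C$.

Let $H_i$ be the reduced identity component of $\Ker\pi_i$. By \ref{three}
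(iii), $\pi_i$ maps the hull of $f(V)$ onto $\Ga^2$. So Prop.~\ref{divisor}
applies. It gives a surjective homomorphism $\pi:\Ga^n\to\Ga^2$ over $\F_q$ such
that $\pi f$ is constant on $Z$ and $\dim\pi f(V)\leq1$. By \ref{three} (i),
$\pi$ is constant on $X$, so $\pi f$ comes from a rational map $T\to\Ga^2$. This
map is constant because $Z$ dominates $T_C$. This contradicts \ref{three} (ii).
\end{proof}

\section{Inseparable points}

We keep the notation of \S7, and we fix a non-principal ultrafilter on the
positive integers. From now on, $\equiv$ without a modulus denotes congruence
modulo $k'$, so that we can compute in vector spaces over $D$ (\ref{forms}).

\begin{para}\label{coordinates}
Let $L$ be an algebraic closure of $K(X)$, and let $x\in L^n$ be the generic
point of $X$. Among its coordinates choose a tuple $\xi\in L^l$ which is a basis
of their $D$-span in $L/K$. Let $\xi_i\in K^l$ be the corresponding coordinates
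of $x_i$. There are a matrix $\Theta$ over $D$ and a vector $\kappa\in K^n$ with
\begin{equation}\label{theta}
x\equiv\Theta\xi+\kappa,\qquad x_i\equiv\Theta\xi_i+\kappa.
\end{equation}
The second congruence follows from the first by clearing denominators and
specializing.

The projection $\xi$ is a finite morphism from $X$ onto a curve
$X_0\subset\Ga^l$, and \emph{no non-zero $k$-form is constant on $X_0$}. The
degrees $[K_s(x_i):K_s(\xi_i)]$ are bounded. Hence $e(\xi_i)\to\infty$ by
Prop.~\ref{unbounded}. By \ref{three} (iii), the two rows of $\pi_i\Theta$ are
independent over $D$. Moreover $\pi_i\Theta\xi_i\equiv-\pi_i\kappa$.
\end{para}

\begin{para}\label{maximal}
Consider pairs $(q',\gamma)$, where $q'$ is a power of $q$ and $\gamma\in K^m$
is a tuple which is independent over $D$ in $K/k'$. Let $\Gamma\subset K/k'$ be
the $D_{q'}$-span of $\gamma$, and put
$$\Sigma_i(q',\gamma)=\{\alpha\in D_{q'}^l\mid\alpha\xi_i\in\Gamma\}.$$
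Let $r(q',\gamma)\leq l$ be the dimension of this space for almost all $i$.

To \emph{enlarge} a pair means to replace $q'$ by a power of $q'$ and to append
entries to $\gamma$. This does not decrease $r(q',\gamma)$. Any finite subset of
$K/k'$ lies in $\Gamma$ after an enlargement. Start with a pair such that
$\Theta$ has entries in $D_{q'}$ and $\kappa$ has entries in $\Gamma$. Then
$\Sigma_i(q',\gamma)$ contains the rows of $\pi_i\Theta$. Enlarge the pair until
no further enlargement increases $r(q',\gamma)$. We fix this pair and write
$r=r(q',\gamma)$. Thus $r\geq2$.
\end{para}

\begin{prop}\label{orbit}
There are a matrix $\alpha\in k[F]^{r\times l}$ of rank $r$, a matrix
$\beta\in k[F]^{r\times m}$, a vector $\delta\in K^r$ and integers
$a_i\to\infty$ with the following properties.

\medskip
{\rm(1)} $\alpha(X_0)-\delta$ lies in a curve defined over $k'$.

\medskip
{\rm(2)} $\alpha\xi_i\equiv\delta+F^{-a_i}\beta\gamma$ for almost all $i$.
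\end{prop}

\begin{proof}
By \ref{taylor} we may assume $\gamma\in K_s^m$. Let $T$ be an affine curve over
$k'$ with function field $k'(t,\gamma)$, on which $t$ and $\gamma$ are regular.
Let $a_i$ be the least multiple of $\log_pq'$ with $a_i\geq e(\xi_i)$, and put
$\xi_i'=F^{a_i}\xi_i\in K_s^l$. For large $i$, some entry of $\xi_i'$ is not in
$K_s^{q'}$.

Let $C$ be the ultrapower of $K$, and let $\zeta(s)\in C[[s]]^l$ be the limit of
the $\tau(\xi_i')$. By \ref{taylor}, $\zeta$ is not constant modulo $s^{q'}$.
Let $X'$ be the base change of $X_0$ along
$$\varphi:K\to C\;;\quad g\mapsto(g^{p^{a_i}})_i.$$
The point $\xi_i'$ lies on the Frobenius twist $X_0^{(p^{a_i})}$. The
coefficients of the twisted equations are fixed by $\tau$ modulo $s^{p^{a_i}}$.
Hence $\zeta(s)$ lies on $X'$. Since $\varphi$ restricts to an automorphism of
$k$, no non-zero $k$-form is constant on $X'$.

Consider the free left $\F_{q'}[F]$-module
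$$M_i=\{(\lambda,\mu)\in\F_{q'}[F]^{l+m}\mid\lambda\xi_i'+\mu\gamma\in k'\}.$$
It has rank $r$ for almost all $i$, because $F^{a_i}$ is central in $D_{q'}$ and
$\gamma$ is independent. If $F\cdot(\lambda,\mu)\in M_i$, then
$(\lambda,\mu)\in M_i$. So a basis of $M_i$ stays independent modulo $F$. It
defines a homomorphism $\Ga^{l+m}\to\Ga^r$ over $\F_{q'}$ with surjective
differential. The limit of these is a homomorphism $y$ of formal groups over
$\F_{q'}$. Its kernel has codimension $r$, and
$$y\big(\zeta(s)-\zeta(0),\ \tau(\gamma)-\gamma\big)=0.$$

The pair $(\zeta,\tau)$ is a point of $X'\times T_C$ with values in $C[[s]]$. Let
$Z$ be its Zariski closure, and let $f:Z\to\Ga^{l+m}$ be induced by the
inclusion of $X'$ and by $\gamma$. Condition \ref{setup} (ii) holds because
$\tau(t)=t+s$. So Thm.~\ref{ax} applies. If $Z=X'\times T_C$, the hull of $f(Z)$
is $\Ga^{l+m}$, and the theorem gives $r\leq1$, which is false. Hence $Z$ is a
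curve, and it dominates both factors. The theorem now shows that the hull of
$f(Z)$ has codimension $\geq r$.

Thus there is an $r\times(l+m)$ matrix $(\alpha',-\beta)$ over $k[F]$, of rank
$r$, which is constant on $f(Z)$. No non-zero $k$-form is constant on
$\gamma(T)$, so $\alpha'$ has rank $r$. Let $Y\subset\Ga^r$ be the closure of
$\beta\gamma(T)$, a variety over $k'$. Then the closure of $\alpha'(X')$ is the
curve
$$Y_C+\big(\alpha'\zeta(0)-\beta\gamma\big).$$
Let $\alpha$ be obtained by applying $\varphi^{-1}$ to the coefficients of
$\alpha'$. Then $F^{a_i}\alpha=\alpha'F^{a_i}$ for almost all $i$. Let $X_1$ be
the closure of $\alpha(X_0)$. By \L o\'s's theorem,
\begin{equation}\label{translate}
X_1^{(p^{a_i})}=Y_K+\big(F^{a_i}\alpha\xi_i-\beta\gamma\big)
\quad\text{for almost all $i$.}
\end{equation}
Taking one such $i$, we find $X_1=(Y_1)_K+\delta$ for a curve $Y_1$ over $k'$
and a vector $\delta\in K^r$. This proves (1).

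We claim that only finitely many translations preserve $X_1$. Otherwise $X_1$ is
a coset of a subgroup $B$ of dimension $1$. Using \eqref{translate} for two
different values of $a_i$, we see that $B$ equals one of its non-trivial
Frobenius twists. So $B$ is defined over $k$. Since $r\geq2$, a non-zero
$k$-form $\lambda$ kills $B$. Then the non-zero form $\lambda\alpha$ is constant
on $X_0$, which is impossible. This proves the claim.

It follows that only finitely many translations carry $Y_K$ to
$(Y_1^{(p^{a_i})})_K$. Both curves are defined over $k'$, so these translations
are by vectors with entries in $k'$. By \eqref{translate}, one of these vectors
is $F^{a_i}\alpha\xi_i-\beta\gamma-F^{a_i}\delta$. This proves (2).
\end{proof}

\begin{para}
End of the proof of Thm.~\ref{thmA}. Enlarge $(q',\gamma)$ to a pair
$(q'',\gamma'')$, with span $\Gamma''$, such that $\alpha$ and $\beta$ are
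defined over $\F_{q''}$ and $\delta$ has entries in $\Gamma''$. By
Prop.~\ref{orbit} (2), the rows of $\alpha$ lie in $\Sigma_i(q'',\gamma'')$ for
almost all $i$. By the maximality in \ref{maximal}, they form a basis of it.
Hence the fixed $D_q$-vector space
$$\Lambda=\{\lambda\in D_q^n\mid
\lambda\Theta=\mu(\lambda)\alpha\ \text{ for some }\mu(\lambda)\in D_{q''}^r\}$$
contains the two rows of $\pi_i$ for almost all $i$. The vector $\mu(\lambda)$
is unique, and it depends $D_q$-linearly on $\lambda$.

Let $h=\log_pq''$ and $\Phi=F^h$. For almost all $i$ we can write $a_i=a+hb_i$
with $a$ fixed. The $b_i$ take infinitely many values on every set of the
ultrafilter. Define $D_q$-linear maps $u,v:\Lambda\to\Gamma''$ by
$$u(\lambda)=\mu(\lambda)\delta+\lambda\kappa,\qquad
v(\lambda)=\mu(\lambda)F^{-a}\beta\gamma.$$
By \eqref{theta} and Prop.~\ref{orbit} (2),
$$\lambda x_i\equiv u(\lambda)+\Phi^{-b_i}v(\lambda)
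\qquad(\lambda\in\Lambda).$$
So for almost all $i$, the kernel of $u+\Phi^{-b_i}v$ contains the rows of
$\pi_i$, and has dimension $\geq2$ over $D_q$.

Now regard $u$ and $v$ as linear maps between finite dimensional spaces over the
commutative field $\F_p(\Phi)$. For all but finitely many $c\in\F_p(\Phi)$, the
rank of $u+cv$ is at least the rank of $u$. Taking $c=\Phi^{-b_i}$, we conclude
that $\Ker u$ has dimension $\geq2$ over $D_q$. Clearing denominators, we find a
surjective homomorphism $\pi:\Ga^n\to\Ga^2$ over $\F_q$ whose rows lie in
$\Ker u$. For each row $\lambda$ of $\pi$, \eqref{theta} gives
\begin{equation}\label{last}
\lambda x\equiv\mu(\lambda)(\alpha\xi-\delta).
\end{equation}

By Prop.~\ref{orbit} (1), the entries of $\alpha\xi-\delta$ lie in an
algebraically closed subfield of $L$ of transcendence degree $1$ over $k'$. By
\eqref{last}, so do the entries of $\pi(x)$. Hence $\pi(X)$ lies in a curve over
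$k'$, and $\pi$ is constant on $X$ by \ref{three} (i). Since $\xi$ is
independent in $L/K$, each row $\lambda$ of $\pi$ satisfies $\lambda\Theta=0$,
and so $\mu(\lambda)=0$. Then \eqref{last} gives $\lambda x\in k'$. This
contradicts \ref{three} (ii), and Thm.~\ref{thmA} is proved. \qed
\end{para}

\end{document}
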